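# Local uniformisation in mixed characteristic by transfer from positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We reduce Zariski's local uniformisation problem over a discrete valuation ring of mixed characteristic, with infinite perfect residue field $k$, to the same problem over $k$. Embedded local uniformisation over $k$ implies embedded local uniformisation of all valuations in mixed characteristic. For valuations of rational rank one, the non-embedded statement over $k$ is enough. The function field is not extended, and there is no restriction on the dimension or the residue characteristic.

## 1. Introduction

Local uniformisation is the form of resolution of singularities that treats one valuation at a time. For arithmetic schemes it is known up to dimension three. Resolution over fields of positive characteristic has recently been announced in all dimensions, but arithmetic schemes are not defined over a field. In this article we show how to pass from one setting to the other.

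Let $B$ be a noetherian local domain, dominated by a valuation $v$ of its fraction field $K$. We say that $v$ admits *local uniformisation* if it dominates a regular local ring $B'$, essentially of finite type over $B$, with $B\subseteq B'\subseteq K$. It admits *embedded local uniformisation* if, in addition, any given finite subset of $B\setminus\{0\}$ can be made to consist of monomials, up to units, in one regular system of parameters of $B'$. This is the "weak embedded" version of [NS14]. For a field $k$ we consider two statements.

**Hypothesis $\mathrm{LU}(n)$.** Local uniformisation holds whenever $B$ is essentially of finite type over $k$ and $\operatorname{trdeg}(K/k)\le n$.

**Hypothesis $\mathrm{ELU}(n)$.** Embedded local uniformisation holds in the same cases.

**Theorem 1.1.** *Let $\Lambda$ be a discrete valuation ring of characteristic zero whose residue field $k$ is infinite and perfect of characteristic $p>0$. Let $B$ be a local domain that dominates $\Lambda$ and is essentially of finite type over it. Let $d$ be the transcendence degree of $B$ over $\Lambda$, and let $v$ be a valuation of its fraction field that dominates $B$.*

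- (1.1.1) (Theorem 6.2). *If $\mathrm{LU}(d+3)$ holds and $v$ has rational rank one, then $v$ admits embedded local uniformisation.*
- (1.1.2) (Theorem 6.3). *If $\mathrm{ELU}(d+3)$ holds, then $v$ admits embedded local uniformisation, whatever its value group.*

### 1.1. Comparison to known results

Zariski proved local uniformisation over fields of characteristic zero [Zar40]. Excellent surfaces were resolved by Lipman [Lip78]. Cossart and Piltant treated threefolds in positive characteristic [CP08], and arithmetic threefolds a decade later [CP19]. In higher dimension, the mixed characteristic results known to us either allow a finite extension of $K$, as in [dJ96, KK09], or concern special valuations, such as the Abhyankar places of [KK05]. Non-discrete valuations of rational rank one are never Abhyankar.

*Status of the hypotheses.* We do not prove either hypothesis, so Theorem 1.1 is unconditional only as an implication. Perry and Schreieder [PS26] sketch a proof of resolution over perfect fields whose characteristic is large relative to the dimension. They also report, in their Remark 2, that an anonymous Lean project proves resolution in every positive characteristic. We have not verified these proofs.

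Every form of resolution implies $\mathrm{LU}(n)$. Granting the second announcement, (1.1.1) therefore solves the problem for valuations of rational rank one over $\Lambda$, for all $d$ and $p$. For (1.1.2) it suffices to have resolutions that turn a given divisor into one with simple normal crossings. We do not claim that the announcements include this.

### 1.2. Method of proof

If $p$ is divisible by $\varpi^M$ in a regular local ring, then modulo $\varpi^M$ the completed ring agrees with a regular ring of characteristic $p$. Comparisons of this kind go back to Krasner and Deligne [Del84], and underlie tilting [Sch12]. Three obstacles prevent a direct transfer.

1. A uniformising model in characteristic $p$ may have a Jacobian whose value exceeds the available precision. We uniformise the generic point of a polydisc around the valuation instead, and move the result back by a general translation. Such generic points are familiar from the homotopies of Berkovich and of Hrushovski–Loeser [HL16].
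2. A lift of a birational morphism need not be birational. We construct rational functions on the lift by an induction in which Frobenius restores the precision lost by division. We then pass from the completion to an algebraic model by approximation and normalisation, as in [CP19].
3. The given singularity need not be visible modulo $p$. We proceed in small steps, which terminate for the same reason as Néron's smoothening process [BLR90, Chapter 3].

### 1.3. Other results

In characteristic $p$, we show that the non-embedded statement implies the embedded one for valuations of rational rank one, with monomial Jacobian (Theorem 3.1). Under $\mathrm{ELU}$, log canonical thresholds on regular schemes over $\Lambda$ are computed by divisors (Corollary 6.4).

### 1.4. Outline of the paper

Section 2 collects conventions and elementary facts. Sections 3 and 4 take place in characteristic $p$. Section 5 lifts the modifications constructed there, and Section 6 proves Theorem 1.1.

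### 1.5. Open problems

We do not know whether $\mathrm{LU}$ suffices in (1.1.2). For real valuations, the stronger hypothesis enters only in Step 1 of the proof of Theorem 3.1. Finite residue fields are excluded by our use of Lemma 2.3. The method does not give global resolution.

## 2. Notation and conventions

### 2.1. Global assumptions

We fix $\Lambda$ and $k$ as in Theorem 1.1 and a uniformiser $\pi\in\Lambda$. The ring $\Lambda$ is excellent, and its completion is an algebra over $W=W(k)$. A *regular parameter* of a regular local ring is an element of $\mathfrak m\setminus\mathfrak m^2$.

Valuations are written additively. A *real* valuation is a non-trivial valuation with values in $\mathbb R$. Let $\xi:A\to O$ be a homomorphism to a valuation ring. Its *centre* is the preimage of the maximal ideal, and we write $v(f)$ for the value of $\xi(f)$. A *derivation along $\xi$* is a derivation $A\to O$ for the module structure given by $\xi$. If $A$ is noetherian local, $\xi$ is local and $O$ is complete and real, then $\xi$ and all such derivations extend to $\hat A$ by continuity.

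### 2.2. Monomials

A *boundary* in a regular local ring $S$ is a part $u=(u_1,\dots,u_s)$ of a regular system of parameters. Write $S[1/u]=S[1/(u_1\cdots u_s)]$. A *monomial* is a unit of $S[1/u]$, that is, a unit of $S$ times some $u^m$ with $m\in\mathbb Z^s$. Divisors of monomials in $S$ are monomials. The next lemma is classical, cf. [Zar40, Gow05].

**Lemma 2.1** (Making monomials regular). *Let $S$ be a regular local ring with boundary $u$, dominated by a valuation $v$ of its fraction field. Consider finitely many monomials of non-negative value. They lie in a regular local ring $S'$, dominated by $v$, which is a localisation of some $S[u^{m_1},\dots,u^{m_l}]$ and has a boundary $u'$ with $S'[1/u']=S'[1/u]$.*

*Proof.* It suffices to treat one monomial $u^m$. If $m$ has entries of both signs, let $m_i$ be a largest and $m_j$ a smallest entry. Blow up $(u_i,u_j)$ and localise at the centre of $v$. In the new exponent vector, one of $m_i,m_j$ is replaced by $m_i+m_j$, and the other is kept or deleted. Hence either $\max m-\min m$ drops, or fewer entries are extremal. Eventually the entries no longer have both signs, and $v(u^m)\ge0$ forces them to be non-negative. ∎

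### 2.3. Coordinates and lifts

Let $S$ be a regular local ring, essentially of finite type over $k$. *Coordinates* $x=(x_1,\dots,x_n)$ on $S$ consist of a regular system of parameters together with lifts of a separating transcendence basis of the residue field. The ring $S$ is then a localisation of an étale $k[x]$-algebra. The derivations $\partial_i$ and the Hasse derivatives $\partial^{[\nu]}$ act on $S$ and $\hat S$. The $x^I$ with $I\in\{0,\dots,p-1\}^n$ form a basis of $S$ over $S^p$.

Write $S=(E/p)_{\mathfrak q}$ with $E$ étale over $W[x]$. We call the completion $\tilde S$ of $E_{\mathfrak q}$ the *lift* of $S$. It is regular, $p$ is a regular parameter, and $\tilde S/p=\hat S$.

**Reminder 2.2** (Maps out of a lift). Let $A$ be a complete noetherian local ring or a complete real valuation ring, local over $W$. The following statements hold by étaleness.

- A local $W$-homomorphism $\tilde S\to A/p$ lifts to $A$, with any prescribed lifts of the images of the $x_i$.
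- Two local $W$-homomorphisms $\tilde S\to A$ coincide if they agree on the $x_i$ and modulo $\mathfrak m_A$.
- If $\eta$ is such a homomorphism and $\epsilon_1,\dots,\epsilon_n\in\mathfrak m_A$, then so is $\eta_\epsilon(f)=\sum_\nu\eta(\partial^{[\nu]}f)\,\epsilon^\nu$.

The same holds for $\hat S$ and $k$-algebras $A$, with any non-unit in place of $p$.

### 2.4. General points

The *Gauss value* of a polynomial, or of a power series whose coefficients tend to zero, is the least value of a coefficient. It is a valuation.

**Lemma 2.3.** *Let $P_1,\dots,P_l$ be non-zero series of this kind in $n$ variables, over a complete real valued field whose valuation ring contains $k$. Then there is $a\in k^n$ such that $v(P_j(a))$ is the Gauss value of $P_j$ for all $j$.*

*Proof.* Scale the $P_j$ to have Gauss value zero. The product of their reductions is a non-zero polynomial. It does not vanish on all of $k^n$, because $k$ is infinite. ∎

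## 3. Monomialisation in positive characteristic

Let $L/k$ be a function field of transcendence degree $n$, and let $w$ be a real valuation of $L$, trivial on $k$. A *chart* for $w$ is a regular local ring $S$ with a boundary $u$, such that $S$ is essentially of finite type over $k$, has fraction field $L$, and is dominated by $w$. A form $\omega\in\Omega^n_{L/k}$ is *monomial* if it generates $\Omega^n_{S/k}[1/u]$.

**Theorem 3.1** (Monomialisation of functions and forms). *Assume $\mathrm{ELU}(n)$, or assume $\mathrm{LU}(n)$ and that $w$ has rational rank one. Given a finite set $G\subset L^*$ and a non-zero form $\omega\in\Omega^n_{L/k}$, there is a chart for $w$ in which $\omega$ and all elements of $G$ are monomial.*

*Proof.* Let $r$ be the rational rank of $w$, and let $t$ be the transcendence degree of its residue field over $k$. By Abhyankar's inequality, $e=n-r-t$ is non-negative. We use induction on $e$. At the cost of enlarging $G$, we may replace $\omega$ by any other non-zero form.

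**Step 1: Choice of coordinates.** Apply the hypothesis to a local ring dominated by $w$ whose residue field has transcendence degree $t$. Under $\mathrm{ELU}(n)$, also make $r$ elements with independent values monomial. We obtain a regular local ring $S$ of dimension $n-t$ with a regular system of parameters whose values span $w(L^*)\otimes\mathbb Q$. For $r=1$ the spanning property is automatic. Extend this system to coordinates $x$, and take $\omega=dx_1\wedge\dots\wedge dx_n$.

**Step 2: The case $e=0$.** The parameters $u$ now have independent values. Given $0\ne g\in S$, choose $N$ such that all elements of $\mathfrak m^N$ have value greater than $w(g)$. Write
$$g=\sum_{|\nu|\le N}c_\nu u^\nu,$$
where $c_\nu$ is zero or a unit for $|\nu|<N$. Exactly one term has value $w(g)$, its coefficient is a unit, and every other $u^\nu$ that occurs has larger value. By Lemma 2.1 we can make that term divide the others, with non-unit quotients. Then $g$ is monomial, and $\omega$ remains so. Doing this for numerators and denominators of the elements of $G$ settles the case $e=0$.

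**Step 3: Reduction to a rational function field.** Assume $e>0$. Every non-zero element of $S$ is algebraic over $k[x]$, and so divides a non-zero polynomial. Choose such polynomials for numerators and denominators of the elements of $G$.

Suppose that $A$ is a chart for $w|_{k(x)}$ in which these polynomials, the $x_i$ and $\omega$ are monomial. By Lemma 2.1 we may assume $k[x]\subseteq A$. The localisation of $S\otimes_{k[x]}A$ at the centre of $w$ is essentially étale over $A$. It is therefore regular, embeds into $L$, and is a chart as required.

We may thus assume $L=k(x)$. There are $n-t>r$ parameters, so we can omit one of them, say $y=x_n$, without changing the span of the values. Put $F=k(x_1,\dots,x_{n-1})$. Then $L=F(y)$, and $w|_F$ has the same invariants $r$ and $t$ as $w$. We may assume $G\subset F[y]$.

**Step 4: The case where $w(F^*)$ is dense.** Extend $w$ to $\bar F(y)$. This field has the same value group and residue field as $\bar F$. Hence the set of values $w(y-\alpha)$, for $\alpha\in\bar F$, has no maximum. Choose $\alpha\in\bar F$ and $c\in F^*$ such that
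$$w(y-\beta)<w(c)<w(y-\alpha)$$
for every root $\beta$ of an element of $G$.

For a polynomial $f$, let $w'(f)$ be the Gauss value of $f(y+cY)$ as a polynomial in $Y$. For any $\beta\in\bar F$ we have
$$w'(y-\beta)=\min\{w(y-\beta),w(c)\}=\min\{w(\alpha-\beta),w(c)\}.$$
So $w'$ is the Gauss valuation for the variable $(y-\alpha)/c$. Its restriction to $L$ has invariants $r$ and $t+1$, and the inductive hypothesis applies to it.

For $g\in G$ write
$$g(y+cY)=g(y)\Bigl(1+\sum_{i\ge1}q_{g,i}Y^i\Bigr).$$
The $q_{g,i}\in L$ are the elementary symmetric functions of the $c/(y-\beta)$, where $\beta$ runs over the roots of $g$. Hence $w'(q_{g,i})>0$.

By induction and Lemma 2.1, there is a chart for $w'$ that contains the $q_{g,i}$ and in which $G$ and $\omega$ are monomial. Spread it out to a smooth, finitely generated $k$-subalgebra $A$ containing the $q_{g,i}$. We may assume that $u$ defines a divisor with simple normal crossings, off which $\omega$ is a generator and the elements of $G$ are units.

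For $a\in k$, let $\tau_a$ be the $F$-automorphism $y\mapsto y+ca$ of $L$. By Lemma 2.3 we can choose $a$ such that $w\circ\tau_a$ and $w'$ agree on generators of $A$ and on the $q_{g,i}$. The local ring of $A$ at the centre of $w\circ\tau_a$ is then a chart for $w\circ\tau_a$. In it, the elements
$$\tau_a^{-1}(g)=g\cdot\Bigl(1+\sum_{i\ge1}q_{g,i}(-a)^i\Bigr)$$
are monomials, and so is the $\tau_a$-invariant form $\omega$. Its image under $\tau_a$ is the desired chart.

**Step 5: The case where $w(F^*)$ is discrete.** Let $A_0$ be the local ring of $k[x_1,\dots,x_{n-1}]$ at the centre of $w$. Let $A_0\subseteq A_1\subseteq\cdots$ be its quadratic transforms along $w$, all of which are regular. The least value on the maximal ideal of $A_j$ does not increase with $j$, so from some index on it is attained by a fixed element $\varpi$.

From then on, every non-unit of $A_j$ is divisible by $\varpi$ in $A_{j+1}$, and $A_{j+1}[1/\varpi]$ is a localisation of $A_j[1/\varpi]$. So every element of $F^*$ is eventually a unit times a power of $\varpi$. It follows that $V=\bigcup A_j$ is the valuation ring of $F$, with uniformiser $\varpi$. It also follows that $dx_1\wedge\dots\wedge dx_{n-1}$ generates $\Omega^{n-1}_{A_j/k}[1/\varpi]$ for large $j$.

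The two-dimensional regular local ring $V[y]_{(\varpi,y)}$ is dominated by $w$, with algebraic residue extension. By [Abh56, Lemma 12], the valuation ring of $w$ is then the union of its quadratic transforms. Choose a transform $D$ that contains $\varpi^Ng^{\pm1}$ for all $g\in G$ and some $N$. The elements of $G$ are units of $D[1/\varpi]$, and $D[1/\varpi]=D[1/u]$ for a boundary $u$.

All centres that were blown up lie over the closed point of $\operatorname{Spec}V$. We can therefore write $D$ as a local ring of some $V[Z]/(f_1,\dots,f_c)$, in such a way that:

- the elements $(f,u)$ are part of a regular system of parameters of the corresponding local ring of $V[Z]$;
- the map to $\operatorname{Spec}V[y]$ is an open immersion after inverting $\varpi$.

By [EGA IV, §8], these data, the open immersion, and the relations between $\varpi$, $u$ and $G$ descend to $A_j$ for large $j$. The elements $(f,u)$ are linearly independent modulo $\mathfrak m^2$ in the local ring of $V[Z]$, hence also in that of $A_j[Z]$. So the local ring of $A_j[Z]/(f)$ at the centre of $w$ is regular, with boundary $u$. It is the desired chart. ∎

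## 4. Modifications of bounded depth

### 4.1. Statement

**Setting 4.1.** Let $(S,\mathfrak m)$ be a regular local ring, essentially of finite type over $k$, with fraction field $L$ and coordinates $x_1,\dots,x_n$. Let $\xi:\hat S\to O^\flat$ be a local $k$-homomorphism, not necessarily injective, to a complete real valuation ring. Let $\varpi\in\mathfrak m^2\hat S$ have finite value $\rho$, and put $M=4pn^2$. Assume $\mathrm{ELU}(n)$, or assume $\mathrm{LU}(n)$ and that $O^\flat$ has rational rank one.

**Proposition 4.2.** *In Setting 4.1, let $\mathcal F\subset\hat S$ be a finite set containing $\varpi$. There are a regular local ring $S'$, essentially of finite type over $k$ with fraction field $L$, and local $k$-homomorphisms*
$$\hat S\xrightarrow{\ \phi\ }\hat S'\xrightarrow{\ \xi'\ }O^\flat$$
*with composite $\xi$, such that the following holds.*

- (4.2.1) *Up to a unit, $\phi(\varpi)$ is a monomial in a regular system of parameters of $S'$. It divides $\phi(\mathfrak m^N)$ for some $N$. For every $f\in\mathcal F$, one of $\phi(f)$ and $\phi(\varpi)$ divides the other.*
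- (4.2.2) *Let $f,h\in\mathcal F$ satisfy $v(h)\le\rho$, $v(f)\ge v(\varpi h)$, and $v(\partial_if)\ge v(h)$ for all $i$. Then $\phi(\varpi h)$ divides $\phi(f)$.*
- (4.2.3) *For every derivation $D$ along $\xi$ there is a derivation $D'$ along $\xi'$ with $D'\circ\phi=\xi(\varpi)D$.*
- (4.2.4) *Let $R$ be a local domain with an element $\varpi_R$ and an isomorphism $R/\varpi_R^M\cong\hat S'/\phi(\varpi)^M$ taking $\varpi_R$ to $\phi(\varpi)$. Let $\mathcal C\subseteq R$ be a subring whose image in this quotient contains that of $\hat S$. Suppose that $\mathcal C$ contains every $z\in R$ such that $hz\in\mathcal C$ for some $h\in\mathcal C$ dividing a power of $\varpi_R$ in $R$. Then every element of $S'$ is congruent modulo $\varpi_R^2$ to an element of $\mathcal C$.*

**Warning 4.3** (Lifts are not birational). The birational map $(x,y)\mapsto(x,xy)$ has the lift $(x,y)\mapsto(x,xy+py^2)$, which has degree two. Item (4.2.4) will be used to recover birationality. Its proof is the reason for monomialising forms in Theorem 3.1.

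### 4.2. Proof of Proposition 4.2

**Step 1: Reduction to algebraic data.** Let $\mu>0$ be the least value on $\mathfrak m$, so that $\rho\ge2\mu$. Choose $N$ with $(N-1)\mu\ge3\rho$. We will arrange that $\phi(\varpi)^3$ divides $\phi(\mathfrak m^N)$. Changing $\varpi$ and the elements of $\mathcal F$ by elements of $\mathfrak m^N\hat S$ then affects neither the assumptions nor the conclusions. So we may assume $\mathcal F\subset S$.

**Step 2: The generic point of a polydisc.** For $f\in S$ put
$$P_f(Y)=\sum_\nu\xi(\partial^{[\nu]}f)\,\xi(\varpi)^{|\nu|}\,Y^\nu.$$
The map $f\mapsto P_f$ is a ring homomorphism. It is injective on $k[x]$, and hence on $S$, which is algebraic over $k[x]$. The Gauss value of $P_f$ therefore defines a real valuation $w$ of $L$. Its values lie in the value group of $O^\flat$, so Theorem 3.1 applies to it. For $f\in S$ we have
$$\min\{v(f),\rho\}\le w(f)\le v(f).\tag{4.2.5}$$
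In particular $w$ dominates $S$, and $w(f)=v(f)$ if $v(f)\le\rho$. Differentiating $P_f$ with respect to $Y_i$ gives
$$w(\partial_if)\ge w(f)-\rho,\tag{4.2.6}$$
first for $f\in S$ and then for all $f\in L$. Finally, for $f$ and $h$ as in (4.2.2), the definition of $P_f$ and (4.2.5) give
$$w(f)\ge w(\varpi h),\qquad w(\partial_if)\ge w(h).\tag{4.2.7}$$

**Step 3: A chart for $w$.** Let $G$ consist of $\varpi^3$, the monomials of degree $N$ in the parameters of $S$, and the non-zero elements among $f$, $\varpi f$ and $\partial_if$ for $f\in\mathcal F$. By Theorem 3.1 and Lemma 2.1, there is a chart $S_1\supseteq S$ for $w$, with boundary $u_1,\dots,u_s$, in which $G$ and $dx_1\wedge\dots\wedge dx_n$ are monomial.

Extend the boundary to coordinates $u_1,\dots,u_n$. Put $\theta_j=u_j\,\partial/\partial u_j$ for $j\le s$ and $\theta_j=\partial/\partial u_j$ for $j>s$. The element $H=\det(\theta_jx_i)$ is a monomial divisible by $u_1\cdots u_s$. The inverse matrix has entries $\partial_iu_j/u_j$ for $j\le s$ and $\partial_iu_j$ for $j>s$. By (4.2.6), this gives $w(H)\le n\rho$. By Cramer's rule, $H\partial_i$ is an $S_1$-linear combination of the $\theta_j$.

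Write $S_1$ as a localisation of $S[z_1,\dots,z_l]$, where the $z_j$ are non-zero and include $u_1,\dots,u_s$. Write $z_j=g_j/h_j$ with coprime $g_j,h_j\in S$. The ring $S_1[1/u]$ is essentially étale and birational over $S$, so each of its local rings is a local ring of $S$. Since $z_j$ lies in all of them, $h_j$ is a unit of $S_1[1/u]$, that is, a monomial. Put $N_j=\lfloor w(h_j)/\rho\rfloor$.

By Lemma 2.1 we can adjoin finitely many $u^m$ and localise, to get a chart $S_2$ in which:

- (a) $g$ divides $g'$ whenever $g,g'\in G$ and $w(g)\le w(g')$;
- (b) $\varpi^{N_j}$ divides $h_j$, and $h_j$ divides $\varpi^{N_j+1}$;
- (c) $H$ divides $\varpi^n$, and hence so do $u_1,\dots,u_s$.

The $\theta_j$ preserve $S_2$. Consequently:

- (d) the derivations $\varpi^n\partial_i$ preserve the ring.

Spreading out, we find a subring $A\subseteq S_2$, generated over $S$ by the $z_j$, the $u^m$ and the inverse of one element. We may assume that $A$ is regular, that the support of $\operatorname{div}\varpi$ has simple normal crossings, and that (a)–(d) hold in $A$.

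**Step 4: Translating back.** For $a\in k^n$ define a ring endomorphism of $\hat S$ by
$$\tau(f)=\sum_\nu(\partial^{[\nu]}f)\,\varpi^{|\nu|}a^\nu.$$
It is the identity modulo $\varpi\in\mathfrak m^2$, and hence an automorphism. Its inverse is also the identity modulo $\varpi$. So $\tau^{-1}-\mathrm{id}$ is a derivation modulo $\varpi^2$, and there are $b_i\in\hat S$ with
$$\tau^{-1}(f)\equiv f+\varpi\sum_ib_i\,\partial_if\pmod{\varpi^2}.\tag{4.2.8}$$

We have $\xi\tau(f)=P_f(a)$. Apply Lemma 2.3 to numerators and denominators of the generators $z$ of $A$ over $S$, and of the non-zero elements $\varpi\partial_iz$. All these fractions have non-negative $w$-value, by (4.2.6). For suitable $a$, the map $\xi\tau$ therefore extends to $\xi':A\to O^\flat$, and each $\xi'\circ(\varpi\partial_i)$ is a well-defined derivation $A\to O^\flat$.

Let $S'$ be the localisation of $A$ at the centre of $\xi'$. Let $\phi$ be $\tau^{-1}$ followed by the natural map $\hat S\to\hat S'$. Then $\xi'\phi=\xi$.

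**Step 5: Proof of (4.2.1)–(4.2.3).** Let $h\in\mathcal F$ with $v(h)\le\rho$. By (a), $h$ divides $\varpi$ in $S'$. By (4.2.8), it therefore divides $\phi(h)$. The value of $\xi'(h)=P_h(a)$ is at least $w(h)=v(h)$, which is the value of $\xi'\phi(h)$. So $\phi(h)$ is a unit times $h$. This applies in particular to $h=\varpi$.

If $f\in\mathcal F$ has $v(f)\ge\rho$, then $\varpi$ divides $f$ by (4.2.5) and (a), and hence divides $\phi(f)$. In the same way $\varpi^3$ divides $\mathfrak m^N$, and $\tau$ preserves $\mathfrak m^N\hat S$. This proves (4.2.1) and the assertion made in Step 1. Item (4.2.2) follows from (4.2.7), (a) and (4.2.8).

If $D$ is a derivation along $\xi$, then $D\tau=\sum d_i\,\xi\tau\partial_i$ with $d_i\in O^\flat$. The derivation $D'=\sum d_i\,\xi'\circ(\varpi\partial_i)$ satisfies $D'\phi=\xi'(\varpi)D$. Since $\xi'(\varpi)$ and $\xi(\varpi)$ differ by a unit, (4.2.3) follows.

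**Step 6: Approximable elements.** We turn to (4.2.4). After multiplying $\varpi_R$ by a unit, we may assume that it corresponds to $\varpi\in S'$, and we denote both by $\varpi$. For $1\le j\le M$, let $\mathcal E_j\subseteq S'$ be the subring of elements that are congruent modulo $\varpi^j$ to an element of $\mathcal C$. It contains $S$. We note two rules.

- *Division.* If $z\in S'$, if $h$ and $hz$ lie in $\mathcal E_j$, and if $h$ divides $\varpi^i$ with $0\le i<j$, then $z\in\mathcal E_{j-i}$.
- *Frobenius.* If $z\in\mathcal E_j$ and $pj\ge M$, then $z^p\in\mathcal E_M$.

For the first rule, let $\tilde h,\tilde g\in\mathcal C$ approximate $h$ and $hz$ modulo $\varpi^j$. Since $i<j$, the element $\tilde h$ divides $\varpi^i$ in $R$. So $\tilde g/\tilde h$ lies in $R$, hence in $\mathcal C$, and is congruent to $z$ modulo $\varpi^{j-i}$. The second rule holds because $R/\varpi^M$ has characteristic $p$.

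**Step 7: Denominators that are powers of $\varpi$.** Put $M'=3pn^2$. We claim that
$$S'\cap S[1/\varpi]\subseteq\mathcal E_{M'}.\tag{4.2.9}$$
Let $z\in S'$ with $\varpi^qz\in S$. We use induction on $q$. For $q\le1$, the division rule applies. For $q\ge2$, write $z=\sum_Iz_I^p\,x^I$ with $z_I\in L$. Since the $x^I$ form a basis of $S$ over $S^p$, we have $\varpi^{\lceil q/p\rceil}z_I\in S$.

By Taylor's formula,
$$z_I^p=\sum_{J\ge I}\binom JI(-x)^{J-I}\,\frac{\partial^Jz}{J!},\qquad J\in\{0,\dots,p-1\}^n.$$
By (d), and because $\partial_i\varpi\in S$, each $\partial_i$ maps $\varpi^{-j}S'$ into $\varpi^{-j-n}S'$. So $z_I^p\in\varpi^{-pn^2}S'$. As $S'$ is normal, the element $z_I'=\varpi^{n^2}z_I$ lies in $S'$.

Since $\lceil q/p\rceil<q$, the inductive hypothesis gives $z_I'\in\mathcal E_{M'}$. By the Frobenius rule,
$$\varpi^{pn^2}z=\sum_I(z_I')^p\,x^I\in\mathcal E_M.$$
The division rule now gives $z\in\mathcal E_{M-pn^2}=\mathcal E_{M'}$.

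**Step 8: End of proof.** By (b), the elements $h_j/\varpi^{N_j}$ and $g_j/\varpi^{N_j}$ lie in $S'\cap S[1/\varpi]$, and the first of them divides $\varpi$. So $z_j\in\mathcal E_{M'-1}$, by (4.2.9) and the division rule. In particular, there are $\tilde u_j\in\mathcal C$ congruent to $u_j$ modulo $\varpi^{M'-1}$, for $j\le s$.

By (c), each $u_j$ is a unit times a monomial in the regular parameters of $S'$ that divide $\varpi$. Lift these units and parameters to $R$, and let $\hat u_j\in R$ be the resulting lift of $u_j$. Whenever $u^m\in S'$, the element $\hat u^m$ lies in $R$ and lifts $u^m$.

Since $\hat u_j$ divides $\varpi^n$ and $M'-1-n\ge2$, we have $\tilde u_j/\hat u_j\in1+\varpi^2R$. So $\tilde u^m$ lies in $R$, hence in $\mathcal C$, and is congruent to $u^m$ modulo $\varpi^2$.

The ring $\mathcal E_2$ thus contains $S$, the $z_j$ and the $u^m$. By the division rule with $i=0$, it contains the inverse of each of its elements that is a unit of $S'$. Hence $\mathcal E_2=S'$. ∎

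## 5. Lifting to mixed characteristic

Throughout this section, $O$ is the valuation ring of a complete, algebraically closed, real valued field, and $O$ dominates $\Lambda$. Its tilt $O^\flat$ is a complete valuation ring containing $k$, with the same value group. There are an element $p^\flat$ of value $v(p)$ and a $k$-isomorphism $O^\flat/p^\flat\cong O/p$ that preserves values less than $v(p)$, [Sch12, Lemma 3.4].

**Definition 5.1** (Refinement). Let $T$ be a regular local ring, essentially of finite type over $\Lambda$, with residue field $\kappa$. Let $\xi:T\to O$ be a local $\Lambda$-homomorphism with kernel $\mathfrak p$. A *refinement* of $T$ is a regular local ring $T'$, essentially of finite type over $T$, such that $T\subseteq T'\subseteq T_{\mathfrak p}$ and $\xi$ induces a local homomorphism $T'\to O$. We put
$$n(T)=\dim T+\operatorname{trdeg}(\kappa/k).$$
By the dimension formula, $n(T')=n(T)$.

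**Proposition 5.2** (Small steps). *In the setting of Definition 5.1, put $n=n(T)$ and $M=4pn^2$. Let $\varpi\in\mathfrak m_T^2$ be such that $\varpi^M$ divides $p$. Assume $\mathrm{ELU}(n)$, or assume $\mathrm{LU}(n)$ and that $O$ has rational rank one. For every finite set $\mathcal F\subset T$ there is a refinement $T'$ with the following properties.*

- (5.2.1) *The element $\varpi$ is a monomial in $T'$. For every $f\in\mathcal F$, one of $f$ and $\varpi$ divides the other in $T'$.*
- (5.2.2) *Either all elements of $\mathcal F\cap\mathfrak p$ are divisible by $\varpi^2$ in $T'$, or $\xi$ kills a regular parameter of $T'$.*
- (5.2.3) *If $D:T\to O$ is a $\Lambda$-derivation along $\xi$, then $\xi(\varpi)D$ extends to a derivation $T'\to O$.*

*Proof.* Put $\rho=v(\varpi)$, so that $8\rho\le M\rho\le v(p)$.

**Step 1: Passing to characteristic $p$.** Let $x_1,\dots,x_n\in T$ consist of a regular system of parameters and lifts of a separating transcendence basis of $\kappa/k$. Choose an étale $W[x]$-algebra with a prime of residue field $\kappa$ above the kernel of $W[x]\to\kappa$. As in Section 2.3, this defines a regular local ring $S$ over $k$, with coordinates $x$ and lift $\tilde S$. Hensel's lemma gives a surjection $\tilde S\to\hat T$.

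For $f\in\hat T$ we choose a preimage $\tilde f\in\tilde S$, and write $\bar f\in\hat S$ for its reduction. We take $\tilde\varpi\in\mathfrak m_{\tilde S}^2$. If $p=\varpi^Me$, then
$$\gamma=p-\tilde\varpi^M\tilde e$$
is a regular parameter of $\tilde S$ that lies in the kernel. Comparing dimensions gives $\hat T=\tilde S/\gamma$.

The induced map $\hat S\to O/p\cong O^\flat/p^\flat$ lifts to a local $k$-homomorphism $\xi^\flat:\hat S\to O^\flat$. With $\xi^\flat$ and $\bar\varpi$ we are in Setting 4.1.

For $f\in\mathcal F\cap\mathfrak p$ we have $v(\bar f)\ge v(p)$. Put
$$\sigma_f=\min\{\rho,\,v(\partial_1\bar f),\dots,v(\partial_n\bar f)\}.$$
This value is attained on $\hat S$. It is less than $v(p)$, so it is attained on $\hat T$ and on the dense subring $T$. Choose $h_f\in T$ of value $\sigma_f$, taking $h_f=\varpi$ if $\sigma_f=\rho$. Apply Proposition 4.2 to $\bar\varpi$, the $\bar f$ for $f\in\mathcal F$, and the $\bar h_f$. We obtain $S'$, $\phi$ and $\xi'^\flat$.

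**Step 2: Lifting the modification.** Choose coordinates $x'$ on $S'$, with derivations $\partial'_j$, and lift $\phi$ to $\tilde\phi:\tilde S\to\tilde S'$. The element $\tilde\phi(\gamma)$ is congruent to $p$ modulo the square of the maximal ideal. So
$$R=\tilde S'/\tilde\phi(\gamma)$$
is a complete regular local $\hat T$-algebra. It has the same dimension and the same residue field $\kappa'$ as $S'$, and
$$R/\varpi^M=\hat S'/\phi(\bar\varpi)^M.$$
Under this identification, $f\in T$ corresponds to $\phi(\bar f)$.

**Step 3: Lifting the point.** Let $\eta:\tilde S'\to O$ be a local $W$-homomorphism that agrees with $\xi'^\flat$ modulo $p$. Then $\eta\tilde\phi\equiv\xi$ modulo $p$. Consider the matrix
$$J=\bigl(\eta\,\partial'_j\tilde\phi(x_i)\bigr)_{i,j}.$$
Applying (4.2.3) to the derivations $\xi^\flat\partial_i$ gives a matrix $J'$ over $O$ with $JJ'\equiv\xi(\varpi)\cdot\mathrm{id}$ modulo $p$. As $v(p)>\rho$, the matrix $J$ is non-singular and $\xi(\varpi)J^{-1}$ has entries in $O$.

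In the notation of Reminder 2.2, the equations $\eta_\epsilon\tilde\phi(x_i)=\xi(x_i)$ take the form
$$\epsilon=J^{-1}\bigl(c+q(\epsilon)\bigr).$$
Here $c\in pO^n$, and $q$ is a vector of power series over $O$ of order at least two. Since $v(p)-\rho>\rho$, the right hand side is a contraction of the ball $v(\epsilon)\ge v(p)-\rho$.

Replace $\eta$ by $\eta_\epsilon$, where $\epsilon$ is the fixed point. This changes $J$ by terms of value greater than $\rho$, so $\xi(\varpi)J^{-1}$ remains integral. By Reminder 2.2 we now have $\eta\tilde\phi=\xi$. In particular $\eta$ kills $\tilde\phi(\gamma)$, and induces a local homomorphism $\xi':R\to O$ that extends $\xi$.

**Step 4: Algebraisation.** Let $\bar T$ be the image of $T$ in $R$. Elements of $T\setminus\mathfrak p$ are non-zero in $R$, so $T_{\mathfrak p}$ maps to the fraction field of $R$. Call its image $\bar Q$, and put $\mathcal C=R\cap\bar Q$.

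We check the assumptions of (4.2.4). An element of $\mathcal C$ that divides a power of $\varpi$ in $R$ is not killed by $\xi'$, and is therefore a unit of $\bar Q$. By (4.2.1), a power of $\mathfrak m_T$ maps into $\varpi^MR$. So $T$ and $\hat T$ have the same image in $R/\varpi^M$, namely the image of $\hat S$.

Choose a regular system of parameters of $S'$ in which $\phi(\bar\varpi)$ is monomial, together with elements of $S'$ whose residues generate $\kappa'/k$. By (4.2.4), these are congruent modulo $\varpi^2$ to elements $c_1,\dots,c_l\in\mathcal C$. The normalisation of $\bar T[c_1,\dots,c_l]$ is finite by excellence, and lies in the normal ring $R$. Let $T'$ be its localisation at the preimage of $\mathfrak m_R$.

The ring $T'$ has residue field $\kappa'$ and contains a regular system of parameters of $R$. So $\hat T'\to R$ is surjective. The dimension inequality gives
$$\dim R\le\dim T'\le\dim\bar T-\operatorname{trdeg}(\kappa'/\kappa)\le\dim T-\operatorname{trdeg}(\kappa'/\kappa)=\dim R.$$
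Equality holds throughout, and in particular $T\to R$ is injective. The completion of an excellent normal local ring is a domain, [EGA IV, 7.8.3]. Hence $\hat T'\cong R$, and $T'$ is regular.

The ring $T_{\mathfrak p}$ is normal and contains the $c_i$. The elements that were inverted to form $T'$ are not killed by $\xi'$. So $T'\subseteq T_{\mathfrak p}$, and $T'$ is a refinement.

**Step 5: Proof of (5.2.1) and (5.2.2).** By faithful flatness, divisibility in $T'$ can be checked in $R$. An element that divides $\varpi$ in $R/\varpi^2$ also divides it in $R$. Moreover, $\varpi$ is congruent modulo $\varpi^2$ to a unit times a monomial in the regular parameters among the $c_i$. It is therefore itself a unit times that monomial. So (5.2.1) follows from (4.2.1).

Let $f\in\mathcal F\cap\mathfrak p$ and $h=h_f$. By (4.2.2), there is $g\in\hat S'$ with
$$\phi(\bar f)=\phi(\bar\varpi\bar h)\,g.$$
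If $\sigma_f=\rho$, this shows that $\varpi^2$ divides $f$ in $R$.

Otherwise $\sigma_f=v(\partial_i\bar f)<\rho$ for some $i$. Let $D'$ be the derivation that (4.2.3) attaches to $\xi^\flat\partial_i$. Then $D'\phi(\bar f)$ has value $\rho+\sigma_f<2\rho$, which is also the value of $\phi(\bar\varpi\bar h)$. On the other hand, $v(g)\ge v(p)-2\rho>2\rho$. The Leibniz rule shows that $D'g$ is a unit. So $g$ is a regular parameter of $\hat S'$.

Since $h$ divides $\varpi$ in $R$, we get $f=\varpi hf'$ with $f'\equiv g$ modulo $\varpi^{M-2}$. Then $f'$ is a regular parameter of $T'$, and $\xi(f')=0$.

**Step 6: Proof of (5.2.3).** Extend $D$ to $\hat T$ and pull it back to a $W$-derivation of $\tilde S$. The vector
$$(d_j)_j=\xi(\varpi)\,J^{-1}(Dx_i)_i$$
has entries in $O$. The derivation $D'=\sum d_j\,\eta\partial'_j$ of $\tilde S'$ satisfies $D'\tilde\phi=\xi(\varpi)D$, because this holds on the $x_i$. Both $D'$ and $\eta$ kill $\tilde\phi(\gamma)$, so $D'$ descends to $R$. Its restriction to $T'$ is the required extension. ∎

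## 6. Local uniformisation

### 6.1. Real valuations

For discrete valuations, a quadratic transform takes the place of Proposition 5.2.

**Lemma 6.1.** *In the setting of Definition 5.1, suppose that the valuation induced on the residue field of $T_{\mathfrak p}$ is discrete, and that $\varpi\in T$ maps to a uniformiser. Then the localisation $T'$ of $T[\mathfrak m_T/\varpi]$ at the centre of $\xi$ is a refinement that satisfies (5.2.1)–(5.2.3).*

*Proof.* The ring $T'$ is regular, and $\varpi$ is a regular parameter that generates $\mathfrak m_TT'$. This gives (5.2.1). Elements of $\mathfrak m_T^2$ become divisible by $\varpi^2$. If $f\in\mathfrak p$ is a regular parameter of $T$, then $f/\varpi$ is one of $T'$. This gives (5.2.2). Finally, for $g\in\mathfrak m_T$ we have
$$\xi(\varpi)D(g/\varpi)=Dg-\xi(g/\varpi)D\varpi\in O,$$
which gives (5.2.3). ∎

**Theorem 6.2.** *In the setting of Theorem 1.1, let $v$ be a real valuation. Assume $\mathrm{ELU}(d+3)$, or assume $\mathrm{LU}(d+3)$ and that $v$ has rational rank one. Then $v$ admits embedded local uniformisation.*

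*Proof.* Let $K$ be the fraction field of $B$. Let $O$ be the valuation ring of a completed algebraic closure of $K$. It has the same rational rank as $v$.

Call $(T,\xi,\varpi)$ *admissible* if $\xi$ identifies the residue field of $T_{\mathfrak p}$ with $K$, if $n(T)\le d+3$, and if $\varpi$ is as in Proposition 5.2 or as in Lemma 6.1. Admissibility passes to refinements, and to quotients by a regular parameter that lies in $\mathfrak p$. Every admissible triple has refinements satisfying (5.2.1)–(5.2.3).

**Step 1: Admissible triples exist.** Put $n=d+3$ and $M=4pn^2$. By the primitive element theorem, $K$ is generated over the fraction field of $\Lambda$ by $d+1$ elements $z_3,\dots,z_n$ of non-negative value.

If $v$ is discrete, let $z_1$ be a uniformiser. Take for $T$ the localisation of $\Lambda[Z_1,Z_3,\dots,Z_n]$ at the centre of the map $Z_i\mapsto z_i$, and put $\varpi=Z_1$.

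Otherwise, choose $z_1\in K$ with $0<2Mv(z_1)\le v(\pi)$, and put $z_2=\pi/z_1^{2M}$. Take for $T$ the corresponding localisation of
$$\Lambda[Z_1,\dots,Z_n]\big/\bigl(\pi-Z_1^{2M}Z_2\bigr),$$
and put $\varpi=Z_1^2$. The ring $T$ is regular, because the equation is congruent to $\pi$ modulo the square of the maximal ideal. We have $n(T)=n$, and $\varpi^M$ divides $\pi$, hence $p$.

**Step 2: Néron smoothening.** Choose an admissible triple with $n(T)$ minimal. We claim that $\mathfrak p=0$.

Suppose not, and choose $f\in\mathfrak p$ that is a regular parameter of $T_{\mathfrak p}$. As $K$ has characteristic zero, the map
$$\mathfrak pT_{\mathfrak p}/\mathfrak p^2T_{\mathfrak p}\to\Omega^1_{T_{\mathfrak p}/\Lambda}\otimes K$$
is injective. So there is a $\Lambda$-derivation $D:T_{\mathfrak p}\to K$ with $Df\ne0$. After scaling, we may assume $D(T)\subseteq O$.

By minimality, $\xi$ kills no regular parameter of any refinement. Repeated use of (5.2.2) and (5.2.3) therefore gives refinements $T=T_0\subseteq T_1\subseteq\cdots$ with
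$$f/\varpi^{2i}\in T_i\qquad\text{and}\qquad\xi(\varpi)^iD(T_i)\subseteq O.$$
Since $\xi(f)=0$, we have $D(f/\varpi^{2i})=\xi(\varpi)^{-2i}Df$. Hence $v(Df)\ge i\,v(\varpi)$ for all $i$, which contradicts $Df\ne0$.

So $T$ is a regular local subring of $K$, with fraction field $K$, and it is dominated by $v$.

**Step 3: Monomialisation.** Let $g_1,\dots,g_l\in T$ be non-zero. By repeated use of (5.2.1), we pass to a refinement in which $g_j=\varpi^{a_j}g_j'$ with $v(g_j')\le v(\varpi)$. After one more application, $\varpi$ is a monomial and is divisible by all the $g_j'$. The $g_j$ are then monomials. Taking quotients, we can make any finite subset of $K^*$ monomial.

Write $B$ as a localisation of $\Lambda[b_1,\dots,b_q]$. Apply this to the non-zero $b_i$ and to the given finite subset of $B\setminus\{0\}$. By Lemma 2.1 we may assume that all these monomials lie in the regular local ring obtained. This ring is dominated by $v$, so it contains $B$. ∎

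Every valuation of rational rank one is equivalent to a real one, so this proves (1.1.1).

### 6.2. Arbitrary valuations

**Theorem 6.3.** *Assume $\mathrm{ELU}(d+3)$. Let $\mathcal M$ be the class of local domains, essentially of finite type over $\Lambda$, that have transcendence degree at most $d$ over the image of $\Lambda$. Then every valuation dominating a member of $\mathcal M$ admits embedded local uniformisation.*

*Proof.* Novacoski and Spivakovsky [NS14, Theorem 1.2] prove the following for any class of noetherian local domains that is closed under homomorphic images, finitely generated birational extensions and localisations: if embedded local uniformisation holds for all valuations of rank one, then it holds for all valuations. The class $\mathcal M$ has these closure properties.

So let $v$ have rank one and dominate $B\in\mathcal M$. If $p=0$ in $B$, the hypothesis applies. If $p$ is invertible in $B$, we use Hironaka's embedded resolution in characteristic zero [Hir64]. In the remaining case $B$ dominates $\Lambda$, and Theorem 6.2 applies. ∎

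**Corollary 6.4** (Log canonical thresholds). *Assume $\mathrm{ELU}(d+3)$. Let $X$ be a regular integral scheme, separated, flat and of finite type over $\Lambda$, of relative dimension $d$. The log canonical threshold of a non-zero proper ideal $\mathfrak a\subset\mathcal O_X$ is computed by a divisor over $X$. In particular, it is rational.*

*Proof.* The threshold is the infimum of $A_X(E)/\operatorname{ord}_E(\mathfrak a)$ over divisors $E$ over $X$, where $A_X$ denotes the log discrepancy. By Theorem 6.3 and Lemma 2.1, every valuation with a centre on $X$ has a centre on a regular birational model $U\to X$ on which $\mathfrak a$ defines a divisor with simple normal crossings support $\sum D_i$. The Riemann–Zariski space of $X$ is quasi-compact, [ZS60, Chapter VI, Theorem 40], so finitely many such $U$ suffice.

The pair $(U,\sum D_i)$ is log canonical, [Kol13, Corollary 2.11], and $K_{U/X}$ is effective. For $E$ with centre on $U$, we therefore have
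$$A_X(E)\ge\sum_i\operatorname{ord}_E(D_i)\,A_X(D_i),\qquad\operatorname{ord}_E(\mathfrak a)=\sum_i\operatorname{ord}_E(D_i)\operatorname{ord}_{D_i}(\mathfrak a).$$
So the infimum is attained at one of the finitely many $D_i$. ∎
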